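\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\mean}[1]{\langle u\rangle_{#1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Higher integrability for thin-film and Cahn--Hilliard equations]{Higher integrability for the thin-film equation\\ and the degenerate Cahn--Hilliard equation}
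\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the dissipation of weak solutions to degenerate fourth-order equations of thin-film and Cahn--Hilliard type is locally integrable to a power larger than one. The result holds in up to three space dimensions and for all mobility exponents $\frac12<n<3$. In two dimensions it implies that solutions are locally H\"older continuous. This includes the Cahn--Hilliard equation with mobility $u(1-u)$ and logarithmic potential, and the thin-film equation with linear mobility. The proof combines the intrinsic scaling developed for porous medium systems with a local inequality of Bernis type.
\end{abstract}

\section{Introduction and results}

This paper deals with the regularity of weak solutions to the fourth-order degenerate parabolic equation
\begin{equation}\label{eq}
 \partial_tu+\Div\big(b(u)^n\mathbf A\,D\Delta u\big)=\Div\big(b(u)^{\frac n2}F\big),
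 \qquad b(u):=u(1-\kappa u),
\end{equation}
in $\Omega_T:=\Omega\times(0,T)$, where $\Omega\subset\R^d$ is open and $d\in\{1,2,3\}$. Here $n>0$, $\kappa\ge0$, and $\mathbf A$ is a measurable, uniformly elliptic matrix. The solution takes values in $[0,1/\kappa]$, which means $[0,\infty)$ if $\kappa=0$. There are two prototypes. The first is the thin-film equation
\begin{equation}\label{TFE}
 \partial_tu+\Div(u^nD\Delta u)=0,
\end{equation}
in which $n=1$ describes a Hele-Shaw flow and $n=2$ a film with Navier slip. The second is the Cahn--Hilliard equation with degenerate mobility
\begin{equation}\label{CH}
 \partial_tu+\Div\big(u(1-u)\,D(\Delta u-\Psi'(u))\big)=0,
\end{equation}
typically with $\Psi(u)=c_1[u\log u+(1-u)\log(1-u)]+c_2u(1-u)$. Both equations degenerate where the mobility vanishes, and neither has a comparison principle. Their energy bounds $u(t)$ in $W^{1,2}$. This gives continuity if $d=1$, and just fails to do so if $d=2$.

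Our aim is to show that the integrability of the dissipation improves by itself. We find $\eps>0$, independent of the solution, such that
\begin{equation}\label{goal}
 b(u)^{\frac n2}D^3u\in L^{2+\eps}_\loc(\Omega_T)
 \qquad\text{whenever}\qquad \tfrac12<n<3.
\end{equation}
The quantitative statement is Theorem~\ref{thm}. Neither end of the range can be moved, see Remark~\ref{rem:sharp}. For $d=2$ the gain is enough to conclude that solutions are locally H\"older continuous. This applies to the solutions of \eqref{CH} constructed by Elliott \& Garcke \cite{EG}. To our knowledge, their continuity in the plane has been open since that work.

The key idea comes from the paper of B\"ogelein, Duzaar \& Scheven \cite{BDS} on the singular porous medium system. There the shape of a cylinder is matched to the diffusivity at a mean value of the solution. If that mean is too small, the size of the gradient takes over. In both regimes a reverse H\"older inequality follows from an energy estimate and a gluing lemma alone. No comparison or truncation of the solution is needed, which makes the method suitable for higher order equations. For \eqref{eq} it leads to cylinders of radius $r$ and length $\tau$ with
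\[
 \tau=\frac{r^4}{\theta^n},\qquad
 \theta\approx\max\Big\{b(\text{mean of }u),\ (\lambda r^3)^{\frac2{n+2}}\Big\},
\]
where $\lambda^2$ is the level of the dissipation.

Three further ingredients are needed. First, the energy controls only $D\Delta u$, with a degenerate weight. We recover all derivatives from a local inequality of Bernis type. Second, in the non-degenerate regime one has to subtract quadratic polynomials from $u$, and this is not compatible with taking powers of $u$. We therefore separate the times at which $u$ is almost constant from those at which the dissipation is very large. Third, we replace the rising sun construction and the Vitali covering of \cite{BDS} by a subdivision that depends on $\lambda$.

Let us recall the earlier work. Higher integrability goes back to Meyers \& Elcrat \cite{ME} for nonlinear elliptic systems and to Giaquinta \& Struwe \cite{GiSt} for parabolic ones. Kinnunen \& Lewis \cite{KL1} treated systems of $p$-Laplace type, and B\"ogelein \cite{Bo} their higher order versions. Cylinders scaled by the solution itself were introduced for this purpose by Gianazza \& Schwarzacher \cite{GS} and extended to systems in \cite{BDKS,BDS}. For doubly nonlinear and sub-critical systems see \cite{MSS,BDGL,Li}. The results with solution-dependent degeneracy all concern second order equations. For \eqref{TFE} and \eqref{CH} with $d=1$, continuous solutions were obtained by Bernis \& Friedman \cite{BF} and by Yin \cite{Yin}. Existence in higher dimensions is due to \cite{EG,G95,DGG,G04}. Bernis \cite{Be} proved his inequalities for $d=1$ and $\frac12<n<3$. Gr\"un \cite{G01} extended them to higher dimensions for $2-\sqrt{8/(8+d)}<n<3$, a range that excludes $n=1$.

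The closest result is the recent theorem of Cornalba, Fischer \& Maringov\'a Kokavcov\'a \cite{CFM}. By hole-filling they prove H\"older continuity for \eqref{TFE} with $d=2$, for Gr\"un's solutions and hence for $2-\sqrt{4/5}<n<3$. A distinction between good and bad time slices is used there as well. Our continuity result covers the larger range $\frac12<n<3$, measurable coefficients and equation \eqref{CH}. The estimate \eqref{goal} appears to be new in every dimension. All our results are interior ones, and we make no claim on continuity for $d=3$.

\section{Notation and main result}

\subsection{Notations}
We write $B_r(x_o):=x_o+(-r,r)^d$ and $B_r:=B_r(0)$. A \emph{cylinder} is a set $Q=B\times I$ with $B=B_r(x_o)$ and $I=(t_o-\tau,t_o+\tau)$. Its scaling parameter is
\[
 \theta_Q:=(r^4/\tau)^{\frac1n}.
\]
By $kQ=kB\times kI$ we mean the concentric dilation by the factor $k$, and $Q_k:=(-k,k)^{d+1}$. We fix $\phi\in C_0^\infty(B_1)$ with $\phi\ge0$ and $\int\phi=1$, and set
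\[
 \mean B:=\int u(x_o+ry)\phi(y)\,dy,\qquad
 \|v\|_{*,B}:=\sup\Big\{\int_Bv\varphi:\varphi\in C^\infty_0(B),\ |\varphi|+|D\varphi|\le1\Big\}.
\]
Throughout, $q:=\frac53$. We abbreviate $b(u)$ by $b$. On $[0,1/\kappa]$ we have
\begin{equation}\label{b}
 |b'|\le1,\qquad b''=-2\kappa,\qquad (b')^2+4\kappa b=1 .
\end{equation}
No constant will depend on $\kappa$.

We call $u\colon\Omega\to[0,1/\kappa]$ \emph{regular} if it is continuous, belongs to $W^{1,2}_\loc(\Omega)$, and belongs to $W^{3,2}_\loc(\cP)$, where $\cP:=\{b(u)>0\}$. Then $u\in C^1(\cP)$, and $Du=0$ a.e.\ outside $\cP$. Expressions that contain $D^2u$, $D^3u$ or a negative power of $b$ are set equal to zero outside $\cP$. We define
\begin{align*}
 G&:=b^{\frac n2}|D^3u|+b^{\frac{n-1}2}|D^2u|^{\frac32}+b^{\frac{n-4}2}|Du|^3,\\
 Y&:=b^{n-2}|Du|^2|D^2u|^2+b^{n-4}|Du|^6 .
\end{align*}
Then $Y\le2G^2$, and
\begin{equation}\label{Dj}
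 |D^ju|\le b^{1-\frac{j(n+2)}6}G^{\frac j3}\quad\text{on $\cP$, for }j=1,2,3.
\end{equation}
For functions of $(x,t)$ these notions are applied at each time. We put $g:=G+|F|$.

\subsection{General setting and results}
We assume $F\in L^2_\loc(\Omega_T,\R^d)$ and, with constants $0<\nu\le L$,
\[
 \mathbf A(x,t)\xi\cdot\xi\ge\nu|\xi|^2,\qquad |\mathbf A(x,t)\xi|\le L|\xi|\qquad\text{for all }\xi\in\R^d.
\]

\begin{definition}\label{def}
A function $u\in L^\infty_\loc(0,T;W^{1,2}_\loc(\Omega))$ is a \emph{weak solution} of \eqref{eq} if $u(t)$ is regular for a.e.\ $t$, the dissipation $b^n|D\Delta u|^2$ is in $L^1_\loc(\Omega_T)$,
\begin{equation}\label{weak}
 \partial_tu+\Div J=0\quad\text{in }\mathcal D'(\Omega_T),\qquad J:=b^n\mathbf AD\Delta u-b^{\frac n2}F,
\end{equation}
and one of the following zero contact angle conditions holds:
\[
 \text{(Z1)}\quad n<2\ \text{ and }\ u\in L^2_\loc(0,T;W^{2,2}_\loc(\Omega));
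 \qquad\quad\text{(Z2)}\quad Y\in L^1_\loc(\Omega_T).
\]
\end{definition}

Because of \eqref{weak}, we may choose $u$ continuous in time with values in $L^2_\loc(\Omega)$.

\begin{remark}\label{rem:ex}
No existence result is used below, but we indicate where the known solutions fit in. Those of \cite{G04} satisfy (Z2), see also \cite{DNF}. For $n<2$ the constructions in \cite{EG,G95,DGG} give (Z1) through an entropy estimate. They approximate $b^n$ by mobilities $m_\delta$. By the energy estimate the approximate fluxes have the form $m_\delta^{1/2}j_\delta$ with $j_\delta$ bounded in $L^2$. The limit flux is therefore $b^{n/2}j$ with $j\in L^2$, which expresses that the dissipation is finite; compare \cite{ADG}.
\end{remark}

\begin{theorem}\label{thm}
Let $d\le3$, $\frac12<n<3$ and $\sigma>2$. There is $\eps_o=\eps_o(d,n,\nu,L)\in(0,1]$ with the following property. If $u$ is a weak solution of \eqref{eq} with $F\in L^\sigma_\loc(\Omega_T,\R^d)$, then
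\[
 G\in L^{2+\eps}_\loc(\Omega_T)\qquad\text{for }\ 0<\eps\le\eps_1:=\min\{\eps_o,\sigma-2\}.
\]
If $Q=B\times I=B_R(x_o)\times(t_o-R^4,t_o+R^4)$ and $2Q\Subset\Omega_T$, then
\begin{equation}\label{main}
 \fint_QG^{2+\eps}\le c\,\bigg(\frac{\Theta^{\frac{n+2}2}}{R^3}\bigg)^{\eps}\fint_{2Q}g^2+c\fint_{2Q}|F|^{2+\eps},
\end{equation}
where $c=c(d,n,\nu,L,\eps)$ and
\[
 \Theta:=1+\sup_{t\in2I}\fint_{2B}u(t)+R^3\Big(\fint_{2Q}g^2\Big)^{\frac12}.
\]
\end{theorem}

\begin{remark}\label{rem:sharp}
Consider \eqref{TFE}. The stationary solution $u=(x_1)_+^2$ satisfies (Z1) for $n<2$ and has $G=c\,x_1^{n-1}$ on $\cP$. Hence $G\notin L^2_\loc$ if $n\le\frac12$. Now let $n>3$ and $d=2$. Take droplets $h_k(1-|x-x_k|^2/r_k^2)_+$ with disjoint supports in a compact set, where $r_k=2^{-k}$ and $h_k^{n+2}=k^{-2}r_k^4$. Their sum is a stationary solution. The $k$-th droplet has $\int G^2=ck^{-2}$ and $\int G^{2+\eps}\ge ck^{-2-\eps}r_k^{-\eps}$. So (Z2) holds, but $G\notin L^{2+\eps}_\loc$ for every $\eps>0$.
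\end{remark}

\begin{corollary}\label{cor:H}
If $d=2$, then under the assumptions of Theorem~\ref{thm} we have $u\in C^{\alpha,\alpha/4}_\loc(\Omega_T)$ for every $\alpha<\frac{\eps_1}{2+\eps_1}$.
\end{corollary}

The last statement uses the weak formulation of \eqref{CH} from \cite{EG}, with the flux written as in Remark~\ref{rem:ex}. It covers logarithmic and polynomial potentials.

\begin{corollary}\label{cor:CH}
Let $d\le3$, $b(u)=u(1-u)$, and let $\Psi\in C^2(0,1)$ be such that $b\Psi''$ is bounded. Assume that $u\in L^\infty(0,T;W^{1,2}(\Omega))\cap L^2(0,T;W^{2,2}(\Omega))$ with $0\le u\le1$ and $j\in L^2(\Omega_T,\R^d)$ satisfy $\partial_tu+\Div(b^{1/2}j)=0$ and
\begin{equation}\label{EGflux}
 \int_{\Omega_T}b^{\frac12}j\cdot\varphi=-\int_{\Omega_T}\big[\Delta u\Div(b\varphi)+b\Psi''(u)Du\cdot\varphi\big]
\end{equation}
for all $\varphi\in C^\infty_0(\Omega_T,\R^d)$. Then $b^{1/2}D^3u\in L^{2+\eps}_\loc(\Omega_T)$ for some $\eps=\eps(d)>0$. If $d=2$, then $u$ is locally H\"older continuous in $\Omega_T$.
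\end{corollary}

From now on $\frac12<n<3$. We shall often \emph{normalize} a cylinder $Q$. With $\theta=\theta_Q$, this means passing to
\begin{equation}\label{scale}
 \tilde u(y,s):=\theta^{-1}u(x_o+ry,t_o+\tau s).
\end{equation}
This function solves \eqref{eq} with $\kappa\theta$ in place of $\kappa$ and with the same $\nu$ and $L$. The cylinder $kQ$ becomes $Q_k$, the function $b(u)$ is divided by $\theta$, and $G$ and $F$ are multiplied by $r^3\theta^{-(n+2)/2}$.

\section{Auxiliary material}
The statements of this section do not involve time. The first one is \cite[Lemma~6.1]{Giusti}.

\begin{lemma}\label{lem:iter}
Let $f\colon[1,2]\to[0,\infty)$ be bounded and $A,C,\beta\ge0$. If
\[
 f(R_1)\le\tfrac12f(R_2)+A(R_2-R_1)^{-\beta}+C\qquad\text{for }1\le R_1<R_2\le2,
\]
then $f(1)\le c(\beta)(A+C)$.
\end{lemma}

By \eqref{Dj} we have $|Du|^5\le b^{5(4-n)/6}G^q$. Morrey's inequality in $W^{1,5}$ thus gives the next lemma.

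\begin{lemma}\label{lem:morrey}
If $u$ is regular and $B=B_r(x_o)\Subset\Omega$, then
\[
 \big(\osc_Bu\big)^6\le c\,\big(\sup_Bb\big)^{4-n}r^6\Big(\fint_BG^q\Big)^{\frac2q}.
\]
\end{lemma}

We also need a local form of an inequality of Lions \& Villani \cite{LV}.

\begin{lemma}\label{lem:LV}
If $u\in W^{2,2}_\loc(\Omega)$ takes values in $[0,1/\kappa]$ and $0\le\eta\in C^\infty_0(\Omega)$, then
\[
 \int\eta^4\frac{|Du|^4}{b^2}\le c\int\big[\eta^4|D^2u|^2+|D\eta|^4b^2\big].
\]
\end{lemma}

\begin{proof}
Let $f:=-b'/(b+\delta)$ with $\delta>0$. By \eqref{b}, $|f|\le(b+\delta)^{-1}$ and $f'\ge\frac12(b+\delta)^{-2}$. The integral of $\Div(\eta^4f(u)|Du|^2Du)$ vanishes, so
\[
 \int\frac{\eta^4|Du|^4}{(b+\delta)^2}\le c\int\frac{\eta^4|Du|^2|D^2u|+\eta^3|D\eta||Du|^3}{b+\delta}.
\]
Apply Young's inequality and let $\delta\downarrow0$.
\end{proof}

The following inequality extends those of \cite{Be,G01}. As in the systematic approach of \cite{JM}, the point is to find the right combination of integrations by parts.

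\begin{lemma}\label{lem:bernis}
Let $u$ be regular with $b^n|D\Delta u|^2\in L^1_\loc(\Omega)$. Assume that $Y\in L^1_\loc(\Omega)$, or that $n<2$ and $u\in W^{2,2}_\loc(\Omega)$. Then $G\in L^2_\loc(\Omega)$, and for $0\le\eta\in C_0^\infty(\Omega)$ we have
\begin{equation}\label{bernis}
 \int\eta^6G^2\le c\int\eta^6b^n|D\Delta u|^2+c\sum_{j=1}^2\int\eta^{6-j}|D\eta|^j\,b^{\frac{j(n+2)}6}G^{2-\frac j3},
\end{equation}
with $c=c(d,n)$.
\end{lemma}

\begin{proof}
Write $\xi:=Du$ and $H:=D^2u$. Where $\xi\ne0$, put $e:=\xi/|\xi|$ and $\alpha:=He\cdot e$. Fix a smooth non-decreasing $\zeta$ with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$.

Suppose that $V\in W^{1,1}_\loc(\cP,\R^d)$ satisfies $\Div V\ge f_1-f_2$ on $\cP$, with $f_1,f_2\ge0$. Suppose also that $f_2$, $|V|$ and $|V||\xi|/b$ are integrable on $\cP\cap\operatorname{spt}\eta$. Then
\begin{equation}\label{parts}
 \int_\cP\eta^6f_1\le\int_\cP\big[\eta^6f_2+6\eta^5|D\eta||V|\big].
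\end{equation}
To see this, test with $\eta^6\zeta(b/\delta)$. The additional term is at most a constant times the integral of $\eta^6|V||\xi|/b$ over $\{0<b<2\delta\}$, which tends to zero with $\delta$.

\emph{Step 1: the estimate for $Y$.} Let $h:=b^{n-2}$, regarded as a function of $u$, and put
\[
 w:=\min\{h|\xi|^2,k\},\qquad Y_k:=w\big(|H|^2+|\xi|^4/b^2\big).
\]
If $Y\in L^1_\loc$ we take $k=\infty$, so that $Y_k=Y$. Otherwise we take $k<\infty$ and use Lemma~\ref{lem:LV}. In both cases $Y_k\in L^1_\loc(\Omega)$. We shall find a field $V$ with
\begin{equation}\label{V}
 |V|\le cw|\xi|\big(|H|+|\xi|^2/b\big),\qquad \mathcal I:=\Div V-w\,\xi\cdot D\Delta u\ge\tfrac1cY_k.
\end{equation}

Let first $n<2$, and set $s:=2-n\in(0,\frac32)$. We choose
\[
 V:=w\Big[\tfrac35\Delta u\,\xi+\tfrac25H\xi+\frac{h'}{5h}|\xi|^2\xi\Big].
\]
For symmetric matrices $S$ define
\[
 \mathcal Q(S):=\tfrac35\big[(\tr S)^2+2(Se\cdot e)\tr S\big]+\tfrac25\big[|S|^2+2|Se|^2\big].
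\]
The first bracket is at least $-|Se|^2$, so $\mathcal Q(S)\ge\frac25|S|^2$. Where $w=h|\xi|^2$, we compute
\begin{align*}
 \mathcal I&=w\,\mathcal Q(H)+h'|\xi|^4\big(\tfrac45\Delta u+\tfrac65\alpha\big)+\tfrac15h''|\xi|^6\\
 &=w\,\mathcal Q\Big(H+\frac{h'}{3h}\,\xi\otimes\xi\Big)+\Big(\frac{h''}5-\frac{(h')^2}{3h}\Big)|\xi|^6,
\end{align*}
and
\[
 \frac{h''}5-\frac{(h')^2}{3h}=s\,b^{n-4}\Big[\frac{2n-1}{15}(b')^2+\frac25\kappa b\Big]\ge\frac1c\,b^{n-4}.
\]
Here we used $n>\frac12$ and \eqref{b}. Since $|h'/h|\le2/b$, this gives $\mathcal I\ge Y_k/c$. Where $w=k$ we have $Dw=0$ a.e. With $X:=b'|\xi|^2/b$ we then find
\[
 \frac{\mathcal I}k=\tfrac35(\Delta u)^2+\tfrac25|H|^2-\tfrac s5X(\Delta u+2\alpha)+\tfrac s5X^2+\tfrac{2s}5\,\frac{\kappa|\xi|^4}b .
\]
Young's inequality bounds the mixed term by $\frac35(\Delta u)^2+\frac25\alpha^2+\frac{7s^2}{60}X^2$. As $s<\frac{12}7$, we have the strict inequality $\frac{7s^2}{60}<\frac s5$. A slight change of the weights therefore leaves a positive multiple of $|H|^2+X^2$. Since $X^2+4\kappa|\xi|^4/b=|\xi|^4/b^2$, we again obtain \eqref{V}.

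Let now $2\le n<3$, so that $k=\infty$ and $h''\le0$. For
\[
 V_1:=w\Big[\tfrac15\Delta u\,\xi+\tfrac45H\xi-\frac{h'}{5h}|\xi|^2\xi\Big]
\]
the terms containing $h'$ cancel, and $\Div V_1-w\,\xi\cdot D\Delta u$ equals
\[
 \tfrac15w\big[(\Delta u)^2+2\alpha\Delta u\big]+\tfrac45w\big[|H|^2+2|He|^2\big]-\tfrac15h''|\xi|^6\ge\tfrac45w|H|^2.
\]
Moreover, $(-b^{n-3}b')'=b^{n-4}[(3-n)(b')^2+2\kappa b]\ge b^{n-4}/c$. Hence the field $V_2:=-b^{n-3}b'|\xi|^4\xi$ satisfies $\Div V_2\ge\frac1cb^{n-4}|\xi|^6-cw|H|^2$. Adding a small multiple of $V_2$ to $V_1$ yields \eqref{V}.

From $w\le b^{n-2}|\xi|^2$ we get
\[
 w|\xi|\le b^{\frac n2}Y_k^{\frac12},\qquad w|\xi|^2\le b^{\frac{n+2}3}Y_k^{\frac23}.
\]
Thus \eqref{V} implies $\Div V\ge\frac1cY_k-cb^n|D\Delta u|^2$. It also gives $|V|\le cb^{(n+2)/6}Y_k^{5/6}$ and $|V||\xi|/b\le cY_k$. By \eqref{parts},
\begin{equation}\label{Y}
 \int\eta^6Y_k\le c\int\eta^6b^n|D\Delta u|^2+c\int\eta^5|D\eta|\,b^{\frac{n+2}6}Y_k^{\frac56}.
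\end{equation}
Young's inequality gives a bound independent of $k$. So $Y\in L^1_\loc(\Omega)$ in every case, and \eqref{Y} holds for $Y$.

\emph{Step 2: third derivatives.} For Lipschitz functions $\psi$ with compact support in $\cP$, integration by parts gives
\begin{align*}
 \int\psi^2|H|^2&\le c\int\big[\psi^2|\xi||D\Delta u|+|D\psi|^2|\xi|^2\big],\\
 \int\psi^2|D^3u|^2&\le c\int\big[\psi^2|D\Delta u|^2+|D\psi|^2|H|^2\big].
\end{align*}
Take $\psi=\eta^3b^{n/2}\zeta(b/\delta)$. Then $|D\psi|\le c\eta^3b^{n/2-1}|\xi|+c\eta^2|D\eta|b^{n/2}$, uniformly in $\delta$. Let $\delta\downarrow0$. Since $b^{n-2}|\xi|^4\le b^{(n+2)/3}Y^{2/3}$, the first inequality shows $b^n|H|^2\in L^1_\loc(\Omega)$. The second one gives
\begin{equation}\label{D3}
 \int\eta^6b^n|D^3u|^2\le c\int\eta^6\big[b^n|D\Delta u|^2+Y\big]+c\int\eta^4|D\eta|^2b^n|H|^2.
\end{equation}

\emph{Step 3: second derivatives.} The field $V_3:=b^{n-1}|H|H\xi$ satisfies
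\[
 \Div V_3\ge b^{n-1}|H|^3-c\big[b^n|D^3u|^2+Y\big],\qquad |V_3|\le b^{\frac n2}|H|Y^{\frac12},\qquad |V_3||\xi|/b\le Y.
\]
We apply \eqref{parts} and combine the result with \eqref{Y} and \eqref{D3}. This shows $G\in L^2_\loc(\Omega)$. It also proves \eqref{bernis}, because $Y\le2G^2$ and $b^{n/2}|H|\le b^{(n+2)/6}G^{2/3}$.
\end{proof}

By Young's inequality, the sum in \eqref{bernis} can be replaced by $\int|D\eta|^6b^{n+2}$. For a weak solution, $b^{n+2}\le u^{n+2}$ is locally integrable in $\Omega_T$, since $W^{1,2}\subset L^6$ locally and $n+2<6$. Integrating in time, we see that \emph{every weak solution has $G\in L^2_\loc(\Omega_T)$.}

\section{Energy bounds}
As in \cite{BDS}, the equation enters the proof of Theorem~\ref{thm} only through two lemmas. In this and the next two sections, $u$ is a weak solution. Note that $|J|\le cb^{n/2}g$. For a polynomial $P=P(x)$ of degree at most two we put
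\[
 \cR_P:=b^n|D^2(u-P)|^2+(1+b^n)|D(u-P)|^2.
\]
The mollification argument in the next proof is close to one in \cite{DNF}.

\begin{lemma}\label{lem:energy}
If $Q_5\Subset\Omega_T$, then with $c=c(d,\nu,L)$,
\[
 \int_{Q_4}b^n|D\Delta u|^2\le c\int_{Q_5}\big[g|F|+g\cR_P^{1/2}+\cR_P\big].
\]
\end{lemma}

\begin{proof}
Let $0\le\psi\in C_0^\infty(Q_5)$ with $\psi=1$ on $Q_4$. We denote by a subscript $\varrho$ the convolution in $x$ with an even mollifier supported in $B_\varrho$. Put $v:=u-P$ and $v^\varrho:=u_\varrho-P$. For small $\varrho$, the equation $\partial_tv^\varrho=-\Div J_\varrho$ gives
\begin{equation}\label{moll}
 \int_{Q_5}J\cdot\big[D\Div(\psi Dv^\varrho)\big]_\varrho=\frac12\int_{Q_5}\partial_t\psi\,|Dv^\varrho|^2.
\end{equation}
The flux vanishes outside $\cP$. On $\cP$ the integrand on the left converges a.e.\ as $\varrho\downarrow0$, so we only need an integrable majorant.

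Let $\mathcal G^q$ be the Hardy--Littlewood maximal function in $x$ of $G^q\mathbf 1_{Q_5}$. Since $q<2$, we have $\mathcal G\in L^2$. Fix $(x,t)\in\cP$ with $B':=B_{2\varrho}(x)\subset B_5$, and put $b_o:=b(u(x,t))$ and $\omega:=\osc_{B'}u(t)$. We claim that
\begin{equation}\label{dom}
 b_o^{\frac n2}\sup_{B_\varrho(x)}|D^ju_\varrho(t)|\le c\big[b_o^{\frac{n+2}2}+\mathcal G(x,t)\big],\qquad j=1,2,3.
\end{equation}
If $\omega\le b_o/2$, then $b$ is comparable to $b_o$ on $B'$. By \eqref{Dj}, the left-hand side is at most $c\,b_o^{(n+2)(3-j)/6}\mathcal G^{j/3}$, and Young's inequality gives \eqref{dom}. If $\omega>b_o/2$, then $b\le3\omega$ on $B'$, and Lemma~\ref{lem:morrey} gives $\omega^{(n+2)/2}\le c\varrho^3\mathcal G$. Now \eqref{dom} follows from $|D^ju_\varrho|\le c\varrho^{-j}\omega$.

Consequently, a multiple of $g\,(1+b^{(n+2)/2}+\mathcal G)\in L^1(Q_5)$ is a majorant. In the limit, \eqref{moll} becomes
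\[
 \int_{Q_5}J\cdot\big[\psi D\Delta u+\Delta v\,D\psi+D^2v\,D\psi+D^2\psi\,Dv\big]=\frac12\int_{Q_5}\partial_t\psi\,|Dv|^2.
\]
The assertion follows from $J\cdot D\Delta u\ge\nu b^n|D\Delta u|^2-cg|F|$.
\end{proof}

The gluing lemma compares all time slices with one slice on which $u$ is almost constant.

\begin{lemma}\label{lem:glue}
Let $k\in\{3,5\}$ and $Q_k\Subset\Omega_T$. Assume that $b(\mean{B_1}(t))\le1$ for $|t|<k$, and that $\cE:=\|g\|_{L^q(Q_k)}\le1$. Then there is $t_*\in(-k,k)$ such that $u(t_*)$ is regular and, with $a:=\mean{B_1}(t_*)$,
\begin{equation}\label{tstar}
 \|g(t_*)\|_{L^q(B_k)}\le\cE,\qquad \sup_{B_k}|u(t_*)-a|\le c\,\cE^{\frac13}.
\end{equation}
For all $|t|<k$ we have
\begin{equation}\label{glue}
 \|u(t)-u(t_*)\|_{*,B_k}\le c\,\cE,\qquad \|u(t)-a\|_{*,B_k}\le c\,\cE^{\frac13}.
\end{equation}
Here $c=c(d,n,L)$.
\end{lemma}

\begin{proof}
Put $\beta(t):=\|g(t)\|_{L^q(B_k)}$ and $\omega(t):=\osc_{B_k}u(t)$. Then $b\le1+\omega$ on $B_k$, and Lemma~\ref{lem:morrey} gives $\omega^6\le c(1+\omega)^{4-n}\beta^2$. Hence
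\[
 \omega\le c\big(\beta^{\frac13}+\beta^{\frac2{n+2}}\big).
\]
Any regular slice with $\beta(t_*)\le\cE$ therefore satisfies \eqref{tstar}. Since $1+\frac n{n+2}\le q$, we also obtain
\[
 \int_{Q_k}|J|\le c\int_{-k}^k\big(1+\beta^{\frac n{n+2}}\big)\beta\,dt\le c(\cE+\cE^q)\le c\,\cE.
\]
By \eqref{weak}, this integral bounds $\|u(t)-u(t_*)\|_{*,B_k}$. Together with \eqref{tstar}, this proves \eqref{glue}.
\end{proof}

\section{Sobolev--Poincar\'e type inequality}
Let $K\ge1$ and $\lambda>0$, and put
\[
 \mu(r):=K(\lambda r^3)^{\frac2{n+2}}.
\]
We call a cylinder $Q=B\times I$ of radius $r$, with $5Q\Subset\Omega_T$, \emph{intrinsic at level $\lambda$} if two conditions hold. The first is the sub-intrinsic coupling
\begin{equation}\label{sub}
 \mu(r)\le\theta_Q\qquad\text{and}\qquad b(\mean B(t))\le\theta_Q\ \text{ for all }t\in5I.
\end{equation}
The second is the alternative
\begin{equation}\label{super}
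 \theta_Q\le8\mu(r)\qquad\text{or}\qquad \theta_Q\le8\,b(\mean B(t))\ \text{ for all }t\in5I.
\end{equation}
We speak of the \emph{degenerate regime} if \eqref{super}$_1$ holds, and of the \emph{non-degenerate regime} otherwise. These notions are invariant under \eqref{scale} if $\lambda$ is scaled like $G$. For $Q=Q_1$ we have $\lambda\le1$, and $\lambda\ge(8K)^{-(n+2)/2}$ in the degenerate regime.

We begin with a dichotomy for a single time slice.

\begin{lemma}\label{lem:dich}
For $\eps\in(0,1)$ there is $\delta_o=\delta_o(d,n,\eps)>0$ with the following property. Let $v$ be regular near $\overline{B_5}$, and let $a\in[0,1/\kappa]$ satisfy $b(a)\le1$ and $\|v-a\|_{*,B_5}\le\delta_o$. Then, with $G$ formed from $v$,
\begin{equation}\label{dich}
 \sup_{B_5}|v-a|\le\eps\qquad\text{or}\qquad\big(1+\sup_{B_5}b(v)\big)^{n+2}\le\eps\int_{B_5}G^2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\omega:=\sup_{B_5}|v-a|>\eps$. For $\varrho\in(0,1)$, take a cube $B'\subset B_5$ of radius $\varrho$ whose closure contains a point where $|v-a|=\omega$. If $\delta_o$ is small in terms of $\varrho$ and $\eps$, then $|\langle v\rangle_{B'}-a|\le c\varrho^{-d-1}\delta_o\le\eps/2$. Hence
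\[
 \osc_{B'}v\ge\frac\omega2\ge\frac\eps4(1+\omega).
\]
Since $b(v)\le1+\omega$ on $B_5$, Lemma~\ref{lem:morrey} and H\"older's inequality give
\[
 (1+\omega)^{n+2}\le c\,\eps^{-6}\varrho^{6-d}\int_{B_5}G^2.
\]
Choose first $\varrho$ and then $\delta_o$.
\end{proof}

\begin{lemma}\label{lem:poin}
Let $Q_1$ be intrinsic at level $\lambda$, and let $\fint_{Q_5}g^2\le C_1\lambda^2$. For every $\vartheta\in(0,1)$ there is $\delta=\delta(d,n,L,K,C_1,\vartheta)\in(0,1)$ with the following property. If $\|g\|_{L^q(Q_5)}\le\delta\lambda$, then there is a polynomial $P$ of degree at most two such that
\[
 \int_{Q_5}\cR_P\le\vartheta\lambda^2
 \qquad\text{and}\qquad
 \int_{Q_3}G^2\le c\int_{Q_4}b^n|D\Delta u|^2+\vartheta\lambda^2,
\]
with $c=c(d,n)$.
\end{lemma}

\begin{proof}
Let $\eps\in(0,\frac1{16})$. Put $\cE:=\|g\|_{L^q(Q_5)}\le\delta\lambda\le\delta$ and $\gamma(t):=\|G(t)\|_{L^2(B_5)}$. Take $t_*$ and $a$ from Lemma~\ref{lem:glue}. If $\delta$ is small in terms of $\eps$, then Lemma~\ref{lem:dich} applies to $u(t)$ for a.e.\ $t$. We call $t$ \emph{flat} if \eqref{dich}$_1$ holds, and \emph{rough} otherwise. By \eqref{tstar} we may assume that $t_*$ is flat.

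In the degenerate regime we take $P:=a$. In the non-degenerate regime we have $\frac18\le b(a)\le1$, so that $\frac1{16}\le b\le2$ on flat slices. There we define $P$ by
\[
 \int_{B_5}D^j\big(u(t_*)-P\big)=0\qquad\text{for }j=0,1,2.
\]
Poincar\'e's inequality, \eqref{Dj} and \eqref{tstar} give $\|u(t_*)-P\|_{L^1(B_5)}\le c\,\cE$, as well as
\begin{equation}\label{P}
 |D^2P|\le c\,\cE^{\frac23},\qquad |DP|+|P-a|\le c\,\cE^{\frac13}\quad\text{on }B_5.
\end{equation}
For small $\delta$ we thus have $|P-a|\le\eps$. By \eqref{glue}, also
\begin{equation}\label{weakP}
 \|u(t)-P\|_{*,B_5}\le c\,\cE\qquad\text{for }|t|<5 .
\end{equation}

We claim that for a.e.\ $t$,
\begin{align}
 \int_{B_5}\cR_P&\le c\,\eps^{\frac16}\gamma^2+\rho(t),\label{c1}\\
 \int_{B_3}G^2&\le c\int_{B_4}b^n|D\Delta u|^2+c\,\eps^{\frac16}\gamma^2+\rho(t).\label{c2}
\end{align}
Here $\rho(t):=c\int_{B_5}(G^{2/3}+G^{5/3})$ in the degenerate regime, and $\rho(t):=c(\eps)\cE^2$ in the non-degenerate regime. Whenever we use \eqref{bernis}, we take $\eta\in C_0^\infty(B_4)$ with $\eta=1$ on $B_3$.

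\emph{Rough times.} Put $S:=(1+\sup_{B_5}b)^{n+2}$, so that $S\le\eps\gamma^2$. In both regimes $|DP|+|D^2P|\le c$ on $B_5$. Hence \eqref{Dj} gives
\[
 \cR_P\le c\big[S+S^{\frac23}G^{\frac23}+S^{\frac13}G^{\frac43}\big].
\]
The integrands in the sum in \eqref{bernis} are at most $cS^{1/6}G^{5/3}$ and $cS^{1/3}G^{4/3}$. By H\"older's inequality, each of these five terms has integral at most $c\eps^{1/6}\gamma^2$.

\emph{Flat times in the degenerate regime.} Here $b\le2$ and $P$ is constant. By \eqref{Dj}, $\cR_P\le c(G^{2/3}+G^{4/3})$. The sum in \eqref{bernis} is at most $c\int_{B_5}(G^{4/3}+G^{5/3})$. Both claims follow.

\emph{Flat times in the non-degenerate regime.} Put $v:=u(t)-P$. Then $|v|\le2\eps$ and $\|D^3v\|_{L^2(B_5)}\le c\gamma$. The embedding $W^{3,2}(B_5)\subset W^{2,2}(B_5)$ is compact, and $\|\cdot\|_{*,B_5}$ is a weaker norm on $W^{2,2}(B_5)$. Ehrling's lemma and \eqref{weakP} therefore give
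\begin{equation}\label{ehr}
 \|v\|_{W^{2,2}(B_5)}^2\le\eps\gamma^2+c(\eps)\cE^2 .
\end{equation}
This proves \eqref{c1}. Next, \eqref{P} implies
\[
 G^2\le c\big[|D^3v|^2+|D^2v|^3+|Dv|^6+\cE^2\big].
\]
The interior estimate for the Laplacian and the Gagliardo--Nirenberg inequalities give
\begin{align*}
 \int_{B_3}|D^3v|^2&\le c\int_{B_4}|D\Delta u|^2+c\|v\|^2_{W^{2,2}(B_5)},\\
 \int_{B_5}\big[|D^2v|^3+|Dv|^6\big]&\le c\big(\|v\|_{L^\infty}+\|v\|_{L^\infty}^4\big)\|v\|^2_{W^{3,2}(B_5)}.
\end{align*}
With \eqref{ehr}, $|v|\le2\eps$ and $b\ge\frac1{16}$, this proves \eqref{c2}.

It remains to integrate \eqref{c1} and \eqref{c2} in time. We have $\int\gamma^2dt\le cC_1\lambda^2$. In the degenerate regime $\lambda$ is bounded from below, so $\int\rho\,dt\le c\,\cE^{2/3}\le c(K)\delta^{2/3}\lambda^2$. In the non-degenerate regime $\int\rho\,dt\le c(\eps)\delta^2\lambda^2$. The lemma follows if we choose first $\eps$ and then $\delta$ small enough.
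\end{proof}

\section{Reverse H\"older inequality}
We now combine the energy estimate with Lemma~\ref{lem:poin}.

\begin{proposition}\label{prop:RH}
Let $Q$ be intrinsic at level $\lambda$, and assume that
\[
 \fint_{3Q}g^2>\lambda^2,\qquad \fint_{5Q}g^2\le C_1\lambda^2.
\]
Then, with $\delta=\delta(d,n,\nu,L,K,C_1)\in(0,1)$,
\begin{equation}\label{alt}
 \fint_{5Q}G^q>(\delta\lambda)^q\qquad\text{or}\qquad\fint_{5Q}|F|^2>(\delta\lambda)^2.
\end{equation}
In particular,
\[
 \fint_{3Q}G^2\le c\Big(\fint_{5Q}G^q\Big)^{\frac2q}+c\fint_{5Q}|F|^2.
\]
\end{proposition}

\begin{proof}
After normalization, $Q=Q_1$. Suppose that \eqref{alt} fails. Then
\[
 \|g\|_{L^q(Q_5)}+\|F\|_{L^2(Q_5)}\le c\,\delta\lambda.
\]
Given $\vartheta\in(0,1)$, Lemma~\ref{lem:poin} applies once $\delta$ is small. Lemma~\ref{lem:energy} and the Cauchy--Schwarz inequality then give
\[
 \int_{Q_4}b^n|D\Delta u|^2\le c\big(\delta+\vartheta^{\frac12}\big)\lambda^2.
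\]
By the second estimate of Lemma~\ref{lem:poin}, we get $\fint_{Q_3}g^2\le c(\delta+\vartheta^{1/2})\lambda^2$, where $c$ does not depend on $\vartheta$ or $\delta$. For small $\vartheta$ and $\delta$ this contradicts the assumption.
\end{proof}

\section{Proof of the higher integrability}

\subsection{Construction of a system of cylinders}
Fix a level $\lambda>0$. We call a cylinder $Q$ \emph{good} if it is intrinsic at level $\lambda$ and $\fint_{3Q}g^2\le\lambda^2$. The next lemma fixes the constants $K$ and $C_1$.

\begin{lemma}\label{lem:subdiv}
There are $K,C_1\ge1$, depending only on $d,n,L$, such that the following holds. Every good cylinder $Q$ can be divided, up to a null set, into congruent cylinders $Q'$ that are intrinsic at level $\lambda$. Their sides are at most a quarter of those of $Q$, and
\[
 5Q'\subset3Q,\qquad \fint_{5Q'}g^2\le C_1\lambda^2.
\]
\end{lemma}

\begin{proof}
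Let $Q=B\times I$ have radius $r$ and central time $t_o$. Put $\theta:=\theta_Q$ and $m:=b(\mean B(t_o))$. With $M:=2^{13}$, we divide $B$ into cubes $B'$ of radius $r':=r/M$ and set
\[
 \hat\theta:=\max\{m,\mu(r')\}.
\]
From \eqref{sub} and \eqref{super} we obtain
\begin{equation}\label{hat}
 \tfrac18M^{-\frac6{n+2}}\theta\le\hat\theta\le\theta.
\end{equation}
After normalization of $Q$, the level is at most $K^{-(n+2)/2}$, so $\|g\|_{L^q(Q_3)}\le cK^{-(n+2)/2}$. For large $K$ we may apply Lemma~\ref{lem:glue} with $k=3$. We test \eqref{glue}$_2$ with the weights that define $\mean B$ and $\mean{B'}$, use $|b'|\le1$, and scale back. This gives
\begin{equation}\label{close}
 \big|b(\mean{B'}(t))-m\big|\le cK^{-\frac{n+2}6}\theta\le\tfrac12\hat\theta\qquad\text{for all }t\in3I,
\end{equation}
where the last inequality holds by \eqref{hat} once we fix $K=K(d,n,L)$ large enough.

Now divide $I$ into $N$ equal intervals $I'$. The cylinders $Q'=B'\times I'$ have the parameter $\theta'=(N/M^4)^{1/n}\theta$. Let $N$ be the smallest integer with $N\ge4$ and $\theta'\ge2\hat\theta$. By \eqref{hat}, $N\le8M^4$. We claim that $\theta'\le4\hat\theta$. If $N>4$, minimality gives $\theta'\le(5/4)^{1/n}\,2\hat\theta\le4\hat\theta$. If $N=4$, then \eqref{hat} gives
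\[
 \Big(\frac{\theta'}{4\hat\theta}\Big)^n\le2^{n+2}M^{-\frac{8-2n}{n+2}}\le32\,M^{-\frac25}\le1.
\]

Clearly $5Q'\subset3Q$, and the bound on $N$ gives $|3Q|\le C_1|5Q'|$. The coupling \eqref{sub} for $Q'$ follows from \eqref{close} and $\theta'\ge2\hat\theta$. If $\hat\theta=\mu(r')$, then $Q'$ satisfies \eqref{super}$_1$. If $\hat\theta=m$, then \eqref{close} gives $b(\mean{B'}(t))\ge\hat\theta/2\ge\theta'/8$, which is \eqref{super}$_2$.
\end{proof}

\subsection{Stopping time argument}
We normalize the cylinder $Q$ of Theorem~\ref{thm}, for which $\theta_Q=1$. Thus $Q_2\Subset\Omega_T$ and
\[
 \Theta=1+\sup_{|t|<2}\fint_{B_2}u(t)+\Big(\fint_{Q_2}g^2\Big)^{\frac12}.
\]
Fix $1\le R_1<R_2\le2$ and put $r_o:=(R_2-R_1)/6$. We consider levels
\begin{equation}\label{lambda1}
 \lambda\ge\lambda_1:=C_2(R_2-R_1)^{-11}\Theta^{\frac{n+2}2}.
\end{equation}
Since $3+\frac32(n+2)\le11$, we have $\theta_o:=\mu(r_o)\ge C_3r_o^{-3}\Theta$. Here $C_3\ge1$ is as large as we please if $C_2=C_2(d,n,L)$ is large.

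Tile $\R^{d+1}$ by cylinders of radius $r_o$ and parameter $\theta_o$, and keep those that meet $Q_{R_1}$. Their half-length is $r_o^4\theta_o^{-n}\le r_o$, so each of them satisfies $5Q\subset Q_{R_2}$. For large $C_3$ we also have
\[
 b(\mean B(t))\le cr_o^{-d}\Theta\le\theta_o,\qquad
 \fint_{3Q}g^2\le cr_o^{-d-4}\theta_o^n\Theta^2\le\frac{\theta_o^{n+2}}{K^{n+2}r_o^6}=\lambda^2.
\]
Hence these cylinders are good.

We subdivide them by Lemma~\ref{lem:subdiv}. A new cylinder is subdivided again if it is good, and is \emph{stopped} otherwise. This produces countably many disjoint stopped cylinders $Q^i$. Each of them satisfies $5Q^i\subset Q_{R_2}$ and the hypotheses of Proposition~\ref{prop:RH}.

\subsection{Estimate on super-level sets}
Let $\cM f(z)$ be the supremum of $\fint_Q|f|$ over all cylinders $Q$ containing $z$. This is the strong maximal function, which was used in a similar way in \cite{KL2}. It is dominated by the composition of the Hardy--Littlewood operators in $x$ and in $t$, and so it is bounded on $L^p$ for every $p>1$. In particular, the means of $g\in L^2$ over cylinders shrinking to $z$ converge to $g(z)$ for a.e.\ $z$.

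Almost every point of $Q_{R_1}\setminus\bigcup_iQ^i$ lies in a sequence of good cylinders shrinking to it. Therefore $g\le9\lambda$ a.e.\ on this set, and
\[
 \int_{Q_{R_1}\cap\{g>9\lambda\}}g^2\le\sum_i\int_{Q^i}g^2\le c\lambda^2\Big|\bigcup_iQ^i\Big|.
\]
By \eqref{alt}, each $Q^i$ is contained in one of the two sets
\begin{align*}
 E_\lambda&:=\big\{\cM\big(G^q\mathbf 1_{Q_{R_2}\cap\{G>\delta\lambda/2\}}\big)>\tfrac12(\delta\lambda)^q\big\},\\
 E'_\lambda&:=\big\{\cM\big(|F|^2\mathbf 1_{Q_2}\big)>(\delta\lambda)^2\big\}.
\end{align*}
We estimate $|E_\lambda|$ by the boundedness of $\cM$ on $L^{11/10}$. For all $\lambda\ge\lambda_1$ we arrive at
\begin{equation}\label{level}
 \int_{Q_{R_1}\cap\{g>9\lambda\}}g^2\le c\lambda^{\frac16}\int_{Q_{R_2}\cap\{g>\delta\lambda/2\}}g^{\frac{11}6}+c\lambda^2|E'_\lambda|,
\end{equation}
where $c$ and $\delta$ depend only on $d,n,\nu,L$.

\subsection{Proof of the gradient estimate}
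Let $0<\eps\le\min\{1,\sigma-2\}$ and $k>0$. Put
\[
 g_k:=\min\{g,k\},\qquad f(R):=\int_{Q_R}g^2g_k^\eps<\infty.
\]
If $k>\lambda_1$, we multiply \eqref{level} by $\eps\lambda^{\eps-1}$ and integrate over $(\lambda_1,k)$. By Fubini's theorem, the left-hand side is at least $\frac19f(R_1)-\lambda_1^\eps\int_{Q_2}g^2$. The first term on the right is at most
\[
 c\,\eps\int_{Q_{R_2}}g^{\frac{11}6}\min\{2g/\delta,k\}^{\frac16+\eps}\le c\,\eps f(R_2).
\]
The second term is at most $c(\eps)\int_{Q_2}|F|^{2+\eps}$, because $\cM$ is bounded on $L^{1+\eps/2}$. Hence
\[
 f(R_1)\le c_*\eps f(R_2)+9\lambda_1^\eps\int_{Q_2}g^2+c(\eps)\int_{Q_2}|F|^{2+\eps},
\]
with $c_*=c_*(d,n,\nu,L)\ge1$. If $k\le\lambda_1$, this inequality is trivial.

We set $\eps_o:=1/(2c_*)$. For $\eps\le\eps_1$, Lemma~\ref{lem:iter} and \eqref{lambda1} give
\[
 f(1)\le c\,\Theta^{\frac{\eps(n+2)}2}\int_{Q_2}g^2+c\int_{Q_2}|F|^{2+\eps}.
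\]
Letting $k\to\infty$ and scaling back, we obtain \eqref{main}. This proves Theorem~\ref{thm}.\qed

\subsection{Proof of Corollary~\ref{cor:H}}
Since $d=2$, the bound on $u(t)$ in $W^{1,2}$ implies $u\in L^s_\loc(\Omega_T)$ for every $s<\infty$. We have
\[
 |Du|^3\le u^{\frac{4-n}2}G,\qquad |J|\le cu^{\frac n2}g.
\]
By Theorem~\ref{thm}, $Du\in L^{3p}_\loc$ and $J\in L^p_\loc$ for every $p\in(2,2+\eps_1)$. Consider cylinders $Q=B\times I=B_r(x_o)\times(t_o-r^4,t_o+r^4)$ with $r\le1$ in a fixed compact subset of $\Omega_T$. Their measure is $8r^6$. Poincar\'e's inequality on the time slices and \eqref{weak} give
\[
 \fint_Q|u-\mean B(t_o)|\le cr\fint_Q|Du|+cr^3\fint_Q|J|\le C\big(r^{1-\frac2p}+r^{3-\frac6p}\big)\le2Cr^{1-\frac2p}.
\]
We now use Campanato's characterization of H\"older continuity for the metric $|x-y|+|t-s|^{1/4}$, see \cite{DP}. It yields $u\in C^{\alpha,\alpha/4}_\loc(\Omega_T)$ with $\alpha=1-\frac2p$.\qed

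\subsection{Proof of Corollary~\ref{cor:CH}}
Put $F:=b^{1/2}\Psi''(u)Du$ on $\cP$ and $F:=0$ elsewhere. Then $|F|\le c|Du|/b^{1/2}$, so $F\in L^4_\loc(\Omega_T)$ by Lemma~\ref{lem:LV}.

For a.e.\ $t$, the function $u(t)\in W^{2,2}(\Omega)$ is continuous, and \eqref{EGflux} holds on the time slice. By density it holds there for test fields $\varphi/b$ with $\varphi\in C_0^\infty(\cP,\R^d)$. This shows
\[
 b^{\frac12}D\Delta u=j+F\qquad\text{on }\cP.
\]
Hence $u(t)$ is regular, the dissipation is locally integrable, and $b^{1/2}j=bD\Delta u-b^{1/2}F$ a.e.\ in $\Omega_T$. So $u$ is a weak solution of \eqref{eq} with $n=\kappa=1$ and $\mathbf A=\mathrm{Id}$, and it satisfies (Z1). Theorem~\ref{thm} and Corollary~\ref{cor:H} with $\sigma=4$ give the assertions.\qed

\end{document}
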